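\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\e{\varepsilon}

\begin{document}

\title{The scaling limit of last passage percolation\\ with critical heavy-tailed weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In this article, we find the scaling limit of planar Poissonian last passage percolation when the weights have the critical tail $w^{-2}$. The passage time across a square of side $n$ fluctuates on the scale $n(\log n)^{-1/4}$, and the geodesic wanders on the scale $n(\log n)^{-1/2}$. After centering and scaling, the two converge jointly in distribution to a universal limit. The limit solves a renormalized variational problem over the atoms of a LePage series. To remove the cutoff in this problem, we compare two approximations along a geodesic, and we show that their difference is a bounded submartingale indexed by the size of the atoms. As an application, we prove that both fluctuations of the lattice model are smaller than $n$ by a power of $\log n$, as conjectured by Ganguly, Ginsburg and Nam.
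\end{abstract}

\noindent {\em MSC 2020:} Primary 60K35; Secondary 60F05, 60G55

\noindent {\em Keywords:} last passage percolation, heavy tails, LePage series, renormalization

\tableofcontents

\section{Introduction}

In this article, we consider a Poisson random measure (PRM) on $\bR^2\times(0,\infty)$ of intensity $du\,dv\,\mu(dw)$, where $\mu$ is a finite measure such that
\begin{equation}\label{tail}
\lim_{w\to\infty}w^{2}\mu((w,\infty))=1.
\end{equation}
The third coordinate of an atom is its {\em weight}. The {\em last passage time} $M_n$ is the largest total weight of a sequence of atoms in $[0,n]^2$ which increases in both coordinates. An optimal sequence is a {\em geodesic}. We ask for the size and the law of the fluctuations of these two objects.

\medskip

For a tail $w^{-\alpha}$ with $\alpha<2$, a few large weights determine the passage time, and the scaling limit was found by Hambly and Martin \cite{HM}. For $\alpha>2$, the passage time grows linearly \cite{CGGK,martin}. At $\alpha=2$, weights of all sizes contribute. Ganguly, Ginsburg and Nam \cite{GGN} studied this case on the lattice. They proved that the passage time is at least of order $n(\log n)^{3/4}/\log\log n$, and that its fluctuations are $O(n)$. In a remark following their Theorem 2, they conjectured that the fluctuations of the passage time and of the geodesic are both smaller than $n$ by polylogarithmic factors, without specifying the exponents. More recently, Baslingker, Spivak and Vir\'ag \cite{BSV1,BSV2} found the exact condition for linear growth and the order of the mean. The fluctuations which we study are smaller than the mean by a factor $\log n$, so estimates up to constants do not detect them.

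\medskip

We describe the limit first. Let $\phi^2$ be a positive probability density on $\bR$. Let $(T_j,X_j)_{j\ge1}$ be i.i.d.\ with law $\phi^2(x)\,dt\,dx$ on $[0,1]\times\bR$, and let $(\Gamma_j)_{j\geq1}$ be the points of an independent unit rate Poisson process on $\bR_+$. The {\em LePage representation}
\begin{equation}\label{lepage}
(T_j,X_j,W_j)_{j\geq1},\qquad W_j=\Gamma_j^{-1/2}/\phi(X_j),
\end{equation}
gives the atoms of a PRM of intensity $2w^{-3}dt\,dx\,dw$. For $\e>0$, let
\begin{equation}\label{def-G}
G_\e=\max_{h\in H_0^1(0,1)}\Big\{\sum_{j:\,W_j>\e}W_j1_{\{h(T_j)=X_j\}}-\frac12\int_0^1h'(t)^2dt\Big\}.
\end{equation}
For tail indices in $(1/2,2)$, the same problem was introduced by Berger and Torri \cite{BT}, and it is finite without a cutoff. At index $2$, a divergent constant has to be subtracted. The same difficulty occurs for curves in a Brownian potential \cite{OPW,OP}. There the maximum is known up to a bounded error, and \cite{OP} suggests that the cutoff can be removed by renormalization.

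Let $M_r^{w}$ be the passage time when only the weights at most $w$ are kept. We set
\[
\chi(w)=\lim_{r\to\infty}\frac{\bE M_r^{w}}{r},\qquad \chi_n=\chi(n),\qquad
\theta_n=\Big(\frac{2}{\chi_n^{2}}\Big)^{1/3},\qquad \sigma_n=n\Big(\frac4{\chi_n}\Big)^{1/3}.
\]
We join the atoms of the geodesic by straight lines, from $(0,0)$ to $(n,n)$, and write the resulting polygon as
\[
t\mapsto\big(nt+n\theta_nh^{(n)}(t),\ nt-n\theta_nh^{(n)}(t)\big),\qquad t\in[0,1].
\]
Our main result is the following.

\begin{theorem}\label{main}
There exist a real random variable $G$ and a random function $h\in C[0,1]$, not depending on $\mu$, with the following properties.

(a) For suitable constants $b_\e$, $G_\e-b_\e\to G$ in probability as $\e\to0$. Moreover, $\bP(G\geq u)\geq cu^{-3/2}$ for large $u$, and $h\not\equiv0$ a.s.

(b) If \eqref{tail} holds, then
\[
\sigma_n\asymp n(\log n)^{-1/4},\qquad n\theta_n\asymp n(\log n)^{-1/2},
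\]
and for suitable constants $m_n$,
\[
\Big(\frac{M_n-m_n}{\sigma_n},\,h^{(n)}\Big)\stackrel{d}{\longrightarrow}(G,h)\quad\mbox{in }\bR\times C[0,1].
\]
\end{theorem}

As an application, we confirm the conjecture of \cite{GGN} in its original setting.

\begin{theorem}\label{lattice}
Consider up-right paths between opposite corners of an $n\times n$ grid, with i.i.d.\ non-negative weights satisfying $\bP(X>w)\sim w^{-2}$. There exists $c>0$ such that, with probability tending to $1$, the passage time is within $n(\log n)^{-c}$ of a deterministic number, and every geodesic stays within $n(\log n)^{-c}$ of the diagonal.
\end{theorem}

On the lattice we do not obtain the sharp exponents or the limit law. The proof of Theorem \ref{main} uses the invariance of the PRM under the maps $(u,v)\mapsto(\lambda u,v/\lambda)$.

\medskip

We take the representation \eqref{lepage} in the form used by Balan and Jim\'enez \cite{BJ} for SPDEs with stable noise. They expand the solution as a time-ordered series over LePage atoms, condition on the part of the noise which has no moments, and integrate the rest. Some of our estimates resemble this, for a maximum over time-ordered families of atoms. Conditionally on the heavy atoms, the passage times between them have all moments. A series over such families, with Gaussian kernels, then measures how much the geodesic can bias the light atoms which it visits.

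This gives tightness, but each dyadic range of weights still has an effect of order one. To obtain convergence, we compare the true model with one in which the light atoms are replaced by their time constant. As the atoms of the geodesic are revealed in decreasing order of weight, the difference of the two passage times per unit time forms an $L^1$-bounded submartingale. If the difference is truly random at some scale, then inserting three heavy atoms shows that the submartingale moves at that scale. This can happen only at boundedly many scales.

Several other ideas are borrowed. The skeletons of a geodesic appear in \cite{GGN}, and Lemma \ref{count} is the entropy estimate of \cite{BT}. Bounding the error in the mean by random fluctuations goes back to work such as \cite{alexander}. Forcing a geodesic through a prescribed configuration was used in \cite{vdBK}, and in the uniqueness proof for the Liouville metric \cite{GM}, which suggested our strategy. Shear invariance is used as in \cite{BCK,DEHP}.

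\medskip

Section \ref{s-back} contains the background. Section \ref{s-one} gives estimates at a single scale, and Section \ref{s-skel} transfers them to the geodesic. The cutoff is removed in Section \ref{s-cut}. Theorems \ref{main} and \ref{lattice} are proved in Section \ref{s-appl}.

We write $\|\cdot\|_s$ for the norm of $L^s(\Omega)$, $\|X\|_{L^0}=\bE[|X|\wedge1]$, and $|S|$ for the Lebesgue measure of $S$. Ties between optimal sequences are broken by a fixed lexicographic order.

\section{Background}\label{s-back}

In this section, we list the tools which we use, and we define a class of models which contains both the rescaled passage time and its approximations.

\subsection{Poisson tools and a lattice estimate}

Let $\Pi$ be a PRM of intensity $m$. We use three facts from \cite{LP}.

{\em (i) Mecke's formula.} The expected sum of $F(z_1,\ldots,z_k,\Pi)\geq0$ over distinct atoms equals $\int\bE F(z_1,\ldots,z_k,\Pi+\sum_i\delta_{z_i})\,dm^{k}$.

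{\em (ii) Poincar\'e's inequality.} ${\rm Var}\,F(\Pi)\leq\bE\sum_{z\in\Pi}(F(\Pi)-F(\Pi-\delta_z))^2$.

{\em (iii) Harris' inequality.} Two bounded decreasing functions of $\Pi$ have non-negative covariance.

We also use Lemma 3.5 of \cite{martin}: the last passage time on an $n\times n$ grid with i.i.d.\ weights $Y\geq0$ has expectation at most
\begin{equation}\label{martin}
Cn\int_0^\infty\bP(Y>y)^{1/2}dy.
\end{equation}

\subsection{A class of models}

A {\em model} is a quadruple $(\theta,\nu,\e,\kappa)$, where $\theta\in(0,1]$, $\nu$ is a finite measure on $(0,\infty)$, and $\e,\kappa\geq0$. Let $\Pi$ be a PRM on $\bR^2\times(0,\infty)$ of intensity $dt\,dx\,\nu(dw)$. If $q-p=(\Delta t,\Delta x)$ and $\theta|\Delta x|<\Delta t$, we write $p\prec q$ and
\[
g(p,q)=\sqrt{\Delta t^2-\theta^2\Delta x^2}.
\]
A {\em chain} from $p$ to $q$ is a sequence $p=p_0\prec\ldots\prec p_{N+1}=q$ in which $p_1,\ldots,p_N$ are atoms with weights $w_i>\e$. The pairs $(p_i,p_{i+1})$ are its {\em segments}, and its {\em energy} is $\cE=\sum\Delta x^2/\Delta t$. For a chain of duration $r$, we have $\cE\leq r\theta^{-2}$ and
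\begin{equation}\label{energy}
\theta^2\cE/2\leq r-\sum_i g(p_i,p_{i+1})\leq\theta^2\cE.
\end{equation}
Deleting an atom does not increase $\cE$ and does not decrease $\sum g$. For $\rho\in(0,\infty]$, let
\[
L^\rho(p,q)=\max\Big\{\sum_iw_i+\kappa\sum_ig(p_i,p_{i+1})\Big\},
\]
the maximum being over chains with weights at most $\rho$. For $\delta<\rho$,
\begin{equation}\label{decomp}
L^\rho(p,q)=\max\Big\{\sum_iw_i+\sum_iL^\delta(p_i,p_{i+1})\Big\},
\end{equation}
where now the weights lie in $(\delta,\rho]$.

The linear maps which multiply $t+\theta x$ by $\lambda$ and $t-\theta x$ by $1/\lambda$ preserve area, $\prec$ and $g$. Combined with a translation, one of them sends $(p,q)$ to $(o,(r,0))$, where $o=(0,0)$ and $r=g(p,q)$. We call these coordinates the {\em frame} of $(p,q)$. Thus the joint law of the passage times from $p$ to $q$ depends only on $g(p,q)$. We write
\[
L^\rho(r)=L^\rho(o,(r,0)),\qquad f^\rho(r)=\bE L^\rho(r).
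\]
The function $f^\rho$ is superadditive, so $K(\rho):=\lim_{r\to\infty}f^\rho(r)/r=\sup_rf^\rho(r)/r$.

Let $A\geq1$ and $\rho_*=e^{-1/\theta}$.

\begin{hypothesis}\label{H1}
(i) $\nu((w,\infty))\leq Aw^{-2}$ for all $w>0$.

(ii) $K(1)\leq A\theta^{-2}$ and $f^{\rho_*}(\rho_*)\geq A^{-1}\theta^{-2}\rho_*$.
\end{hypothesis}

\begin{hypothesis}\label{H2}
$\e=0$ and $\nu((w/2,w])\geq A^{-1}w^{-2}$ for all $w\in[\rho_*,1]$.
\end{hypothesis}

Until the end of Section \ref{s-cut}, constants depend only on $A$ and on the parameters which are indicated. Dividing $t,x,w$ by $\rho$ preserves $\theta$, the time constants and the form of the bounds on $\nu$. We call this working in {\em units} $\rho=1$.

Under Hypothesis \ref{H1}, superadditivity gives $f^\delta(u)\geq A^{-1}\theta^{-2}(u-\rho_*)$ for $\delta\geq\rho_*$. Taking $u=r-\sum g$ and using \eqref{energy}, we obtain for every chain of duration $r$:
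\begin{equation}\label{stiff}
\sum_if^\delta(g(p_i,p_{i+1}))\leq f^\delta(r)-\frac{\cE}{2A}+\theta^{-2}\rho_*.
\end{equation}

\subsection{Two basic estimates}

Here we assume only Hypothesis \ref{H1}.(i).

\begin{lemma}\label{count}
Let $N(\delta,r,E)$ be the largest number of atoms in a chain from $o$ to $(r,0)$ with weights above $\delta$ and energy at most $E$. For every $s\geq1$,
\[
\|N(\delta,r,E)\|_s\leq C_s(1+\delta^{-1}r^{3/4}E^{1/4}).
\]
\end{lemma}

\begin{proof}
We count the chains with exactly $m$ atoms. Given the times, the first $m$ space increments lie in an ellipsoid of volume at most $(CE/m)^{m/2}(r/m)^{m/2}$. The times range over a simplex of volume $r^m/m!$. Hence $\bP(N\geq m)\leq(C\delta^{-2}r^{3/2}E^{1/2}m^{-2})^m$.
\end{proof}

\begin{lemma}\label{mom}
Let $V$ be the sum of the squared weights on the geodesic of $L^\rho(r)$. If $s\geq2$ is a power of $2$, then $\|L^\rho(r)-f^\rho(r)\|_s\leq C_s(\rho+\|V\|_{s/2}^{1/2})$.
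\end{lemma}

\begin{proof}
Let $\xi=L^\rho(r)-f^\rho(r)$. Deleting an atom changes $\xi$ only if the atom is on the geodesic, and then by at most its weight. By Poincar\'e's inequality,
\[
\bE\xi^{2m}\leq(\bE\xi^m)^2+m^2\|V\|_m(\|\xi\|_{2m}+\rho)^{2m-2}.
\]
Since $\bE\xi=0$, the claim follows by induction over $m=1,2,4,\ldots$.
\end{proof}

If $N_\delta$ counts the weights above $\delta$ on the geodesic, then $V\leq4\sum_\delta\delta^2N_\delta$, the sum being over $\delta=2^{-j}\rho$, $j\geq1$. Lemma \ref{count} with $E=r\theta^{-2}$ gives $\|N_\delta\|_s\leq C_s(1+\theta^{-1/2}r/\delta)$. Therefore
\begin{equation}\label{crude}
\|L^\rho(r)-f^\rho(r)\|_s\leq C_s\big(\rho+\theta^{-1/4}\sqrt{\rho r}\big),\qquad K(2\rho)-K(\rho)\leq C\theta^{-1/2}.
\end{equation}

\section{Estimates at a single scale}\label{s-one}

In this section, we remove the powers of $\theta$ from \eqref{crude}. In Sections \ref{s-one}--\ref{s-cut}, Hypothesis \ref{H1} is in force and $\theta$ is small.

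\begin{theorem}\label{apriori}
Let $\rho\in[\rho_*^{1/4},1]$.

(a) $\|L^\rho(r)-K(\rho)r\|_s\leq C_s\rho(1+r/\rho)^{3/4}$ for all $r>0$ and $s\geq1$.

(b) $K(\rho)-K(\rho/2)\leq C$.

(c) Under Hypothesis \ref{H2}, there exist constants $m_0$ and $c>0$ such that $K(\rho)-K(2^{-m_0}\rho)\geq c$ whenever $2^{-m_0}\rho\geq\rho_*^{1/4}$.
\end{theorem}

\subsection{The random error}

A chain from $p$ to $q$ with weights above $\delta$ is {\em $\delta$-competitive} if
\[
\sum_iw_i+\sum_iL^\delta(p_i,p_{i+1})\geq L^\delta(p,q).
\]
By \eqref{decomp}, the atoms of weight above $\delta$ on a geodesic form such a chain.

\begin{lemma}\label{fluct}
For $\rho\in[\rho_*^{1/2},1]$, $r>0$ and $s\geq1$,
\[
\|L^\rho(r)-f^\rho(r)\|_s\leq C_s\rho(1+r/\rho)^{2/3}.
\]
\end{lemma}

\begin{proof}
Let $s\geq16$ be a power of $2$, and let $F(\rho)$ be one plus the best constant in the stated inequality. By \eqref{crude}, $F\leq C_s\theta^{-1/4}$. Take $\rho\in[\theta^{-2}\rho_*,1]$ and work in units $\rho=1$. Let $R=1+r$, and let $\delta\leq1$ be at least $\rho_*$ in the original units.

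{\em Step 1.} We bound all the $\delta$-competitive chains from $o$ to $(r,0)$. A chain with $\cE\leq R2^i$ lies in the box $B_i=[0,r]\times[-R2^{i/2},R2^{i/2}]$. Let $\Xi_i$ be the maximum of
\[
\frac{|L^\delta(p,q)-f^\delta(g(p,q))|}{\delta+g(p,q)}
\]
over the pairs $p\prec q$ chosen among the two endpoints and the atoms in $B_i$ of weight above $\delta$. Conditioning on these atoms, we get $\bE\Xi_i^s\leq CF(\delta)^s(R/\delta)^42^i$. Set
\[
\Xi=1+\sup_{i\geq0}2^{-i/6}\Xi_i,\qquad Y=1+\sup_{i\geq0}\frac{\delta N(\delta,r,R2^i)}{R2^{i/3}}.
\]
Then $\|\Xi\|_s\leq CF(\delta)(R/\delta)^{4/s}$, and all moments of $Y$ are bounded, by Lemma \ref{count}.

Consider a chain with $N$ atoms of weight above $\delta$ and total weight $W$, and let $y=1+\cE/R$. Choosing $i$ with $y\leq2^i<2y$, we obtain
\begin{equation}\label{Ny}
N\leq2YR\delta^{-1}y^{1/3}.
\end{equation}
If the chain is competitive, \eqref{stiff} gives
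$\cE/(2A)\leq1+W+2\Xi y^{1/6}((N+2)\delta+2r)$, and so
\begin{equation}\label{yW}
y\leq C\big(W/R+Y\Xi y^{1/2}\big).
\end{equation}
If in addition the weights are at most $1$, then $W\leq N$, and therefore
\begin{equation}\label{yN}
y\leq CY^2(\delta^{-3/2}+\Xi^2),\qquad N\leq CR\delta^{-3/2}Y^2\Xi^{2/3}.
\end{equation}

{\em Step 2.} By \eqref{yN}, the geodesic satisfies $\|N_\delta\|_{s/2}\leq C_sR^{7/6}\delta^{-5/3}F(\delta)^{2/3}$. We use this for $\delta\geq\theta$. For $\delta<\theta$, we use the bound preceding \eqref{crude}, which contributes at most $C_sR$ to $\|V\|_{s/2}$. In the original units, Lemma \ref{mom} gives
\[
F(\rho)\leq C_s\sup_{\theta\rho\leq\delta\leq\rho}F(\delta)^{1/3}.
\]
If $\rho\geq\rho_*^{1/2}$, this can be iterated $\lceil\log(1/\theta)\rceil$ times. The bound $F\leq C_s\theta^{-1/4}$ then yields $F(\rho)\leq C_s$.
\end{proof}

\begin{corollary}\label{tight}
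For $Q,\tau>0$, there exists $H=H(Q,\tau)$ with the following property. If $\rho\in[\rho_*^{1/2},1]$ and $r\leq Q\rho$, then with probability at least $1-\tau$, all atoms of all $\rho$-competitive chains from $o$ to $(r,0)$ satisfy $|x|\leq H\rho$ and $w\leq H\rho$.
\end{corollary}

\begin{proof}
Work in units $\rho=\delta=1$. Let $Y'$ be the supremum over $i$ of $2^{-i/3}$ times the largest weight in $B_i$. Then $\bP(Y'>u)\leq CR^2u^{-2}$. Since $W\leq2NY'y^{1/3}$, relations \eqref{Ny} and \eqref{yW} give $y^{1/3}\leq CY(Y'+\Xi)$. This bounds both the positions and the weights.
\end{proof}

\subsection{The error in the mean}

\begin{proof}[Proof of Theorem \ref{apriori}]
Let $b^\rho(r)=K(\rho)r-f^\rho(r)\geq0$. For now take any $\rho\in[8\rho_*^{1/2},1]$ and work in units $\rho=1$. Write $L=L^1$, $f=f^1$, $b=b^1$ and $t=1/8$.

{\em Step 1.} We show that
\begin{equation}\label{b-rec}
b(r)\leq2b(t)+C(1+r)^{3/4}\qquad\mbox{for }r\geq2t.
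\end{equation}
First, $f(\lambda r)\geq\lambda^2f(r)$ for $\lambda\leq1$. Indeed, replacing $r$ by $\lambda r$ is equivalent to multiplying $\nu$ by $\lambda^2$ and $\kappa$ by $\lambda$, and we may thin the geodesic. In particular, $f(g(o,(t,x)))\geq(1-\theta^2/t^2)f(t)\geq f(t)-8A$ for $|x|\leq1$.

Let $u\geq t$, and let $\mathcal F_u$ be generated by the atoms up to time $u$. For $o\prec(u,x)$ and $j=\lfloor x\rfloor$, concatenation and independence give
\[
L(o,(u,x))+f(t)-8A\leq\bE[L(o,(u+t,j))\,|\,\mathcal F_u]\leq f(u+t)+1-\frac{j^2}{2A(u+t)}+\xi_j.
\]
Here we used \eqref{stiff}, and $\xi_j$ is the centered conditional expectation. With $S=1+u$, Lemma \ref{fluct} gives $\|\xi_j\|_{12}\leq CS^{2/3}$. Hence
\[
\bE\max_{|j|\leq S}|\xi_j|\leq CS^{3/4},\qquad
\sum_{|j|>S}\bE\Big(\xi_j-\frac{j^2}{2AS}\Big)_+\leq CS^8\sum_{|j|>S}\Big(\frac S{j^2}\Big)^{11}\leq C.
\]
Cutting the polygon of a geodesic at time $u$, we see that $f(2u)\leq2\bE\sup_xL(o,(u,x))$. Consequently, $f(2u)\leq2f(u+t)-2f(t)+CS^{3/4}$. With $u=t+z$, this reads
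\[
b(2t+z)\leq b(t)+\tfrac12b(2t+2z)+C(1+z)^{3/4}.
\]
We iterate and use $b(r)=o(r)$ to obtain \eqref{b-rec}.

{\em Step 2.} By \eqref{yN}, $f(1)\leq f^t(1)+C$, and so $K(1)-K(t)\leq b(1)+C$. Also,
\begin{equation}\label{b-small}
b(r)\leq r(K(1)-K(r))+b^r(r)\qquad\mbox{for }r\leq1.
\end{equation}
Insert these bounds in \eqref{b-rec} with $r=1$. In the original units, the function $B(\rho)=b^\rho(\rho)/\rho$ then satisfies $B(\rho)\leq\frac13B(\rho/8)+C$. Since $B\leq A\theta^{-2}$, a number $O(\log(1/\theta))$ of iterations gives $B(\rho)\leq C$ for $\rho\geq\rho_*^{1/3}$. This proves (b) in this larger range.

Let now $\rho\geq\rho_*^{1/4}$, in units $\rho=1$. For $\theta^2\leq r\leq1$, \eqref{b-small} gives $b(r)\leq Cr(1+\log(1/r))\leq C$. For $r\leq\theta^2$, we have $b(r)\leq K(1)r\leq A$. Together with \eqref{b-rec} and Lemma \ref{fluct}, this proves (a).

{\em Step 3.} We prove (c), in units $\rho=1$ and with $\delta=2^{-m_0}$. With probability at least $c'>0$, there is an atom of weight in $(1/2,1]$ with time in $[1/3,2/3]$ and $x^2\leq1/(24A)$. By \eqref{energy}, passing through it reduces $K(\delta)\sum g$ by at most $1/4$. We use this atom when it exists, and no atom of weight above $\delta$ otherwise. By (a),
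\[
K(1)\geq f(1)\geq K(\delta)+c'/4-C\delta^{1/4}.
\]
It suffices to take $m_0$ large.
\end{proof}

\section{The skeletons of the geodesic}\label{s-skel}

In this section, we show that rare events for the light atoms remain rare along the geodesic, with constants which do not depend on the number of scales.

Let $\rho_k=2^{-k}$, $L_k=L^{\rho_k}$, $K_k=K(\rho_k)$ and $o'=(1,0)$. We only consider levels $k$ with $\rho_k\geq\rho_*^{1/4}$. The {\em skeleton} $\cP_k$ is the chain formed by the atoms of weight above $\rho_k$ on the geodesic of $L_0(o,o')$. We denote by $N_k$, $\cE_k$ and $h_k:[0,1]\to\bR$ its number of atoms, its energy and its polygon. The symbol $\sum_{\cP_k}$ is a sum over its segments. Let
\[
d_k=\int_0^1(h_k'-h_{k-1}')^2dt,\qquad a_k=1+\sum_{j=1}^k2^{-(k-j)/2}\,\bE d_j.
\]
On each segment of $\cP_{k-1}$, the slope $h_{k-1}'$ is the average of $h_k'$. Hence $\cE_k=\sum_{j\leq k}d_j$. By \eqref{yN}, $\|\cE_k\|_4+\|N_k\|_2\leq C4^k$. The notation $o(1)$ refers to $\theta\to0$ with the levels fixed, and is uniform over the models.

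\begin{lemma}\label{number}
$\bE N_k\leq C2^ka_k^{1/4}$.
\end{lemma}

\begin{proof}
Fix a continuous function $\varphi$. For a finite time-ordered family $\pi$ of atoms $(t_i,x_i)$ with times in $(0,1)$, let
\[
\cE^\varphi(\pi)=\sum_{i\geq1}\frac{(y_i-y_{i-1})^2}{t_i-t_{i-1}},\qquad y_i=x_i-\varphi(t_i),\quad t_0=y_0=0.
\]
For atoms of intensity at most $\iota$, Mecke's formula and the inequality $1\leq e^u\prod_ie^{-u(t_i-t_{i-1})}$ give
\[
\bE\sum_\pi e^{\#\pi-\lambda\cE^\varphi(\pi)}\leq e^u\sum_{N\geq0}(C\iota\lambda^{-1/2}u^{-3/2})^N\leq2\exp(C'\iota^{2/3}\lambda^{-1/3}),
\]
where $u$ is chosen so that the ratio of the series is $1/2$.

The quantities $N_k,h_j,d_j$ make sense for any chain from $o$ to $o'$ with weights in $(\rho_k,1]$. If $\pi_j$ is the family of its atoms with weights in $(\rho_j,\rho_{j-1}]$, then $d_j\geq\cE^{h_{j-1}}(\pi_j)$. We integrate the levels $j=k,k-1,\ldots,1$ in turn, conditionally on the heavier atoms, with $\iota=A4^j$ and $\lambda=\eta2^j$. For $\eta\leq1$, this gives
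\begin{equation}\label{nested}
\bE\sum_{\rm chains}\exp\Big(N_k-\eta\sum_{j\leq k}2^jd_j\Big)\leq\exp(C\eta^{-1/3}2^k).
\end{equation}
Keep only the term of $\cP_k$ and apply Jensen's inequality. Then $\bE N_k\leq2^k(C\eta^{-1/3}+\eta a_k)$, and we take $\eta=a_k^{-3/4}$.
\end{proof}

A measurable family of random variables or events indexed by pairs $p\prec q$ is {\em $k$-local} if each member depends only on the atoms of $\Pi$ with weight at most $\rho_k$ and time strictly between those of $p$ and $q$. Atoms of weight at most $\e$ are allowed here.

\begin{lemma}\label{select}
There exists $c_*>0$ such that the following statements hold for $0\leq m\leq k$.

(a) If $\mathcal A(p,q)$ are $k$-local events of probability at most $c_*16^{-m}$, then
\[
\rho_k\bE\sum_{\cP_k}1_{\mathcal A}\leq C2^{-m/2}a_k.
\]

(b) If $S\subset(0,\infty)$ and $|S|\leq c_*16^{-m}\rho_k$, then
\[
\rho_k\bE\sum_{\cP_k}1_{\{g\in S\}}\leq C2^{-m/2}a_k+o(1).
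\]
\end{lemma}

\begin{proof}
In case (a), call a pair {\em marked} if $\mathcal A$ occurs. In case (b), call it marked if $g\in S$ and its slope is at most $1/(2\theta)$ in absolute value. The steeper segments contribute $o(1)$. Indeed, $N_k$ is bounded in $L^2$, the skeleton lies in a fixed large box with high probability, and such a box contains a steep pair of heavy atoms or endpoints with probability $o(1)$.

Let $j=k-m$ and $\lambda=2^j$. At most $2N_j+2$ segments of $\cP_k$ have an endpoint in $\cP_j$. Among the other marked segments, we can choose at least half with distinct endpoints. Let $D$ be the number chosen, and $\pi$ the family of their endpoints. Then $\cE^{h_j}(\pi)\leq\sum_{j<i\leq k}d_i$.

Let $Z$ be the sum of
\[
\exp\Big(D-\sum_{i\leq j}2^id_i-\lambda\cE^{h_j}(\pi)\Big)
\]
over all chains with weights in $(\rho_j,1]$, all $D\geq0$, and all families of $D$ marked pairs of atoms with weights in $(\rho_k,\rho_j]$. We require that the pairs occupy disjoint time intervals, each inside one segment of the chain. Their marks are independent of each other and of the atoms heavier than $\rho_k$.

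We argue as in Lemma \ref{number}, with $u=\lambda$. Integration over the first atom of a pair gives a factor at most
\[
A4^k\int_0^\infty\!\!\int_\bR e^{-\lambda t-\lambda y^2/t}dy\,dt\leq C4^m.
\]
In case (a), the second atom gives at most $C4^mc_*16^{-m}$. In case (b), write the increment of the pair as $(t,vt)$, and let $v_0$ be the slope of $h_j$ there. The second atom gives at most
\[
A4^k\int_{|v|\leq1/(2\theta)}\int_0^\infty te^{-\lambda t(1+(v-v_0)^2)}1_S\big(t\sqrt{1-\theta^2v^2}\big)dt\,dv\leq C4^k\lambda^{-1}|S|,
\]
because $te^{-at}\leq1/a$. In both cases, the product of the two factors is at most $1/(2e)$ if $c_*$ is small. By \eqref{nested}, $\bE Z\leq\exp(C2^j)$. Jensen's inequality now gives
\[
\bE D\leq C2^j+\sum_{i\leq k}2^{i\wedge j}\bE d_i\leq C2^{k-m/2}a_k.
\]
The same bound holds for $\bE N_j$, by Lemma \ref{number} and the inequality $a_j\leq2^{m/2}a_k$.
\end{proof}

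\begin{lemma}\label{transfer}
Let $U(p,q)\geq0$ be $k$-local, with $\|U(p,q)\|_s\leq C_s$ for all $p,q,s$. Then $\rho_k\bE\sum_{\cP_k}U^s\leq C_s'a_k$ for every integer $s\geq1$.
\end{lemma}

\begin{proof}
For $i\geq i_0(s)$, we have $\bP(U>2^i)\leq c_*16^{-m}$ with $m=2(s+1)i$. As long as $m\leq k$, Lemma \ref{select} gives $\rho_k\bE\sum_{\cP_k}1_{\{U>2^i\}}\leq C2^{-(s+1)i}a_k$. Together with Lemma \ref{number}, this treats the segments with $U\leq2^{k/(2s+2)}$.

For the others, $U^s\leq2^{-8k}U^{s'}$ with $s'=s+16(s+1)$. Recall the boxes $B_i$ from Lemma \ref{fluct}. The sum of $U^{s'}$ over all pairs of endpoints and atoms heavier than $\rho_k$ in $B_i$ has $L^2$-norm at most $C_s16^k2^i$. The probability that $B_i$ is the first box containing $\cP_k$ is at most $C(4^k2^{-i})^4$. By the Cauchy--Schwarz inequality, $\bE\sum_{\cP_k}U^{s'}\leq C_s2^{8k}$.
\end{proof}

We will combine this lemma with the following consequence of H\"older's inequality and Lemma \ref{number}:
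\begin{equation}\label{holder}
\bE\sum_{\cP_k}U\rho_k(1+g/\rho_k)^{7/8}\leq Ca_k^{7/32}\Big(\rho_k\bE\sum_{\cP_k}U^8\Big)^{1/8}.
\end{equation}

\begin{proposition}\label{levels}
(a) $\bE\cE_J\leq CJ$ and $\sum_{k=1}^Ja_k\leq CJ$.

(b) Under Hypothesis \ref{H2}, there exists $c_1>0$ such that, for large $J$, at least $c_1J$ levels $k\leq J$ satisfy $\rho_k\bE N_k\geq c_1$.
\end{proposition}

\begin{proof}
Let $W$ be the total weight of $\cP_J$, and let $\zeta=L_J-K_Jg$. Then
\begin{equation}\label{balance}
L_0(o,o')=W+K_J\sum_{\cP_J}g+\sum_{\cP_J}\zeta.
\end{equation}
By Theorem \ref{apriori}, Lemma \ref{transfer} and \eqref{holder}, $\bE\sum_{\cP_J}|\zeta|\leq Ca_J^{1/2}$. Moreover,
\[
\bE W\leq2\sum_{k\leq J}\rho_k\bE N_k\leq C\sum_{k\leq J}a_k^{1/4}.
\]
The left-hand side of \eqref{balance} has mean at least $K_0-C\geq K_J-C$, and $\theta^2K_J\geq1/A$. So \eqref{energy} gives $\bE\cE_J\leq C\sum_{k\leq J}a_k^{1/2}$. Thus $\Sigma=\sum_{k=1}^Ja_k$ satisfies $\Sigma\leq J+C\bE\cE_J\leq J+C\sqrt{J\Sigma}$. This proves (a).

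By Theorem \ref{apriori}.(c), $K_0-K_J\geq cJ-C$. Hence \eqref{balance} gives $\bE W\geq cJ-C\sqrt J$, and so $\sum_{k\leq J}\rho_k\bE N_k\geq c'J$ for large $J$. By (a) and Lemma \ref{number}, $\sum_{k\leq J}(\rho_k\bE N_k)^2\leq CJ$. Part (b) follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Removal of the cutoff}\label{s-cut}

In this section, we prove that the light atoms can be replaced by their time constant, at the cost of a deterministic shift. This is the central step.

Fix a model satisfying Hypotheses \ref{H1} and \ref{H2}, and an integer $J$. We mark with a prime all objects related to the model $(\theta,\nu,\rho_J,K_J)$, built from the same $\Pi$. In particular, $L_J'=K_Jg$. By \eqref{crude}, this model satisfies Hypothesis \ref{H1} with constant $2A$ when $\theta$ is small, depending on $J$. For $k\leq J$, let
\[
R_k=L_k-L_k',\qquad\gamma_k=K_k-K_k'.
\]
Since $\gamma_J=0$, Theorem \ref{apriori}.(b) gives $|\gamma_k|\leq CJ$. A chain which is optimal in \eqref{decomp} for one model is admissible for the other, and therefore
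\begin{equation}\label{sandwich}
\sum_{\cP_k'}R_k\leq R_0(o,o')\leq\sum_{\cP_k}R_k.
\end{equation}
We write $\sum_k^*$ for the sum over the segments of both $\cP_k$ and $\cP_k'$, and we set
\[
D_k=\bE\,{\textstyle\sum_k^*}\,|R_k-\gamma_k\Delta t|.
\]
By \eqref{sandwich}, $\bE|R_0(o,o')-\gamma_k|\leq D_k$.

\begin{theorem}\label{compare}
Let $\eta>0$. If $J\geq J_0(A,\eta)$ and $\theta\leq\theta_0(A,\eta,J)$, then $D_l\leq\eta$ for some level $l\in[c_1J/8,J]$.
\end{theorem}

\subsection{A submartingale along the geodesic}

Define the $k$-local variables
\[
U_k=\frac{|R_k-\gamma_kg|}{\rho_k(1+g/\rho_k)^{7/8}}.
\]
By Theorem \ref{apriori},
\begin{equation}\label{U-mom}
\|U_k\|_s\leq C_s(1+g/\rho_k)^{-1/8}.
\end{equation}
Call a level $k\in\{1,\ldots,J\}$ {\em tame} if $a_k+a_k'\leq C_1$. By Proposition \ref{levels}, we can choose $C_1=C_1(A)$ so that at most $c_1J/8$ levels are not tame. At a tame level, \eqref{energy} and \eqref{holder} give
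\begin{equation}\label{DU}
D_k\leq C\big(\rho_k\bE\,{\textstyle\sum_k^*}\,U_k^8\big)^{1/8}+o(1).
\end{equation}
In particular $D_k\leq C$, by Lemma \ref{transfer}.

Let $J_1$ be the largest tame level. For $k\leq J_1$, define functions $r_k,\tilde r_k$ on $[0,1]$ by
\[
r_k=\frac{R_k}{\Delta t}-\gamma_{J_1},\qquad\tilde r_k=\frac{R_k}{g}-\gamma_{J_1}\qquad\mbox{on each segment of }\cP_k.
\]
Let $\mathbb Q=\bP\otimes dt$, $\psi(x)=\log(1+e^x)$ and $\Psi_k=\int\psi(r_k)\,d\mathbb Q$.

\begin{lemma}\label{submart}
We have $0\leq\Psi_0\leq\ldots\leq\Psi_{J_1}\leq C$. If $i<l\leq J_1$ and $\mathbb Q(|\tilde r_l-\tilde r_i|\geq\beta)\geq\beta'$, then $\Psi_l-\Psi_i\geq c(\beta,\beta')>0$ for small $\theta$. The constants do not depend on $J$.
\end{lemma}

\begin{proof}
The second inequality in \eqref{sandwich} also holds inside each segment of $\cP_i$. It says that $r_i$ is at most the average of $r_l$ over that segment. Hence $(r_k)$ is a submartingale under $\mathbb Q$. Both $r_0$ and $r_{J_1}$ have $L^1(\mathbb Q)$-norm at most $D_{J_1}\leq C$, so all the $r_k$ are bounded in $L^1(\mathbb Q)$. Since $\psi$ is increasing and convex, the first claim follows, and
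\[
\Psi_l-\Psi_i\geq\int\big[\psi(r_l)-\psi(r_i)-\psi'(r_i)(r_l-r_i)\big]d\mathbb Q.
\]
By \eqref{energy}, $g/\Delta t\to1$ in $\mathbb Q$-measure as $\theta\to0$. Thus $r_k-\tilde r_k\to0$ in $\mathbb Q$-measure, and the set $\{|r_l-r_i|\geq\beta/2,\ |r_i|\leq C/\beta'\}$ has measure at least $\beta'/2$. The integrand is non-negative, and it is bounded below on this set by strict convexity.
\end{proof}

\subsection{Inserting three atoms}

Fix $\tau\in(0,1)$, and let
\[
S_l=\{r>0:\ \bP(U_l(o,(r,0))>\tau)>\tau\}.
\]
We say that the level $l$ is {\em flat} if $|S_l|\leq\tau\rho_l$.

\begin{lemma}\label{force}
There exist integers $m,m',k_0$ with $k_0>m'$, and $c_2>0$, depending only on $A$ and $\tau$, such that the following holds for small $\theta$. If $k\geq k_0$ is tame, $\rho_k\bE N_k\geq c_1$, and the level $l=k+m\leq J_1$ is not flat, then
\[
\Psi_{k+m}-\Psi_{k-m'-1}\geq c_2.
\]
\end{lemma}

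\begin{proof}
By \eqref{U-mom}, $S_l\subset(0,Q\rho_l]$ for some $Q=Q(\tau)\geq1$. Let $S=S_l\cap[\tau\rho_l/2,\infty)$, so that $|S|\geq\tau\rho_l/2$. Let $\beta=\tau/(4Q)$. If $g(p,z)\in S$, then
\begin{equation}\label{abnormal}
\bP\big(|R_l(p,z)/g(p,z)-\gamma_l|>4\beta\big)>\tau.
\end{equation}
Again by \eqref{U-mom}, there is $Q'=Q'(\tau)\geq1$ such that, if $g(z,q)\geq Q'\rho_l$, then
\begin{equation}\label{normal}
\bP\big(|R_l(z,q)/g(z,q)-\gamma_l|\leq\beta\big)\geq1/2.
\end{equation}
Call a triple of points $p\prec z\prec q$ {\em defective} if:

(i) both $g(p,z)$ and $g(z,q)$ are at least $\tau\rho_l/2$;

(ii) the values of $R_l/g$ on $(p,z)$ and $(z,q)$ differ by at least $3\beta$;

(iii) no $\rho_l$-competitive chain from $p$ to $z$, or from $z$ to $q$, contains an atom.

\medskip

{\em Step 1. Defective triples have positive probability.} In units $\rho_l=1$, let $\mathcal T$ be the set of triples such that $p\in[0,1]\times[-1,1]$, $g(p,z)\in S$, $g(z,q)\in[Q',Q'+1]$, and both space increments are at most $1$ in absolute value. For small $\theta$, these triples have times in $[0,Q+Q'+4]$. In the original units, $|\mathcal T|\geq c(\tau)\rho_l^6$.

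Fix a triple in $\mathcal T$. By \eqref{abnormal}, \eqref{normal} and independence, (ii) holds with probability at least $\tau/2$. Apply Corollary \ref{tight} in the frames of $(p,z)$ and $(z,q)$. We obtain a region $\mathcal B$ of area at most $C(\tau)\rho_l^2$ such that, with probability at least $1-\tau/4$, no non-empty competitive chain is made of atoms outside $\mathcal B$. This event and (ii) are jointly independent of the atoms in $\mathcal B$ heavier than $\rho_l$. The probability that there are no such atoms is bounded below. Hence the triple is defective with probability at least $c_0=c_0(\tau)>0$.

\medskip

{\em Step 2. Most pairs have many defective triples within reach.} Choose $m_1$ so that the bounds $C2^{-m_1/2}C_1$ from Lemma \ref{select} are at most $c_1/5$. Let $\alpha_0=\min(c_*16^{-m_1},c_1/5)$.

Consider a pair $a\prec b$ with $g(a,b)\in[\alpha_0\rho_k,\rho_k/\alpha_0]$. In its frame, place $n_0$ time translates $\mathcal T_1,\ldots,\mathcal T_{n_0}$ of $\mathcal T$ in disjoint time intervals within the middle third. We can make $n_0$ as large as we wish by increasing $m$. For a triple in one of these sets, let
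\[
\Delta=L_k(a,b)-L_k(a,p)-L_k(p,z)-L_k(z,q)-L_k(q,b)\geq0.
\]
By \eqref{energy} and Theorem \ref{apriori}.(a), $\bE\Delta\leq C(\tau)\rho_k$.

Let $V(a,b)$ be the measure of the set of defective triples in $\bigcup_i\mathcal T_i$ with $\Delta\leq\rho_{k-m'}$. For other values of $g(a,b)$, let $V(a,b)=0$. Let $\mathcal G$ be generated by the atoms of weight at most $\rho_k$. Then $\overline V=\bE[V|\mathcal G]$ is $k$-local.

The averages of $\bP({\rm defective}\,|\,\mathcal G)$ over the sets $\mathcal T_i$ are independent, lie in $[0,1]$, and have mean at least $c_0$. So each of them is at least $c_0/2$ with probability at least $c_0/2$. Applying Markov's inequality to the measure of $\{\Delta>\rho_{k-m'}\}$, we obtain
\[
\bP\big(\overline V(a,b)<c_0|\mathcal T|/4\big)\leq(1-c_0/2)^{n_0}+C(\tau)n_02^{-m'}.
\]
We fix $n_0$ and $m$, and then $m'$, so that this is at most $\alpha_0$. We take $k_0=\max(m_1,m'+1)$.

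\medskip

{\em Step 3. The same holds along the geodesic.} The skeleton $\cP_k$ has at least $c_12^k$ segments on average. At most $\alpha_02^k$ of them have $g>\rho_k/\alpha_0$. Lemma \ref{select}.(b) bounds the number with $g<\alpha_0\rho_k$. Lemma \ref{select}.(a) bounds the number of the remaining ones with $\overline V<c_0|\mathcal T|/4$. For small $\theta$, at least $c_12^k/5$ segments are left on average. Hence
\begin{equation}\label{many}
\bE\sum_{\cP_k}V\geq\bE\sum_{\cP_k}\overline V\geq c(\tau)2^k\rho_l^6.
\end{equation}
To justify the first inequality, use Mecke's formula to integrate over the possible skeletons $\pi$, and condition on $\mathcal G$. The event that $\Pi\cup\pi$ has skeleton $\pi$ is decreasing in the atoms of $\Pi$ heavier than $\rho_k$. For a segment $(a,b)$ of $\pi$, the variable $V(a,b)$ is not affected by the atoms of $\pi$. It depends on the other heavy atoms only through (iii), so it is also decreasing. Harris' inequality applies.

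\medskip

{\em Step 4. Insertion.} Take a triple counted by $\sum_{\cP_k}V$. Add atoms at $p,z,q$ with weights $w_1,w_2,w_3\in(\rho_{k-m'},\rho_{k-m'-1}]$, and let $L$ be the value of $L_0(o,o')$ before the insertion. There is a chain through the three new atoms with value at least $L+w_1+w_2+w_3-\Delta$. A chain which omits the $i$-th of them has value at most $L+w_1+w_2+w_3-w_i$. Since $w_i>\Delta$, the new geodesic visits all three. By (iii), they are consecutive in the new skeleton $\cP_l$.

By Mecke's formula, Hypothesis \ref{H2} and \eqref{many}, the expected number of defective triples of consecutive atoms of $\cP_l$, with weights at most $\rho_{k-m'-1}$, is at least
\[
c(\tau)\,\rho_{k-m'}^{-6}\,2^k\rho_l^6\geq c'(\tau)2^k.
\]
The function $\tilde r_{k-m'-1}$ is constant over the time interval of such a triple. By (ii), it differs from $\tilde r_l$ by at least $\beta$ on one of the two segments. By (i), this segment has duration at least $\tau\rho_l/2$, and it belongs to at most two triples. Therefore $\mathbb Q(|\tilde r_l-\tilde r_{k-m'-1}|\geq\beta)\geq c''(\tau)$, and Lemma \ref{submart} concludes the proof.
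\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
Fix a small $\tau$. For large $J$, Proposition \ref{levels} provides at least $c_1J/2$ levels $k\geq c_1J/8$ such that $\rho_k\bE N_k\geq c_1$ and both $k$ and $k+m$ are tame. By Lemmas \ref{submart} and \ref{force}, the level $k+m$ fails to be flat for at most $C(m+m'+1)/c_2$ of them. This number does not depend on $J$. So for large $J$ there is a level $l\geq c_1J/8$ which is tame and flat.

We apply Lemma \ref{select} to both models, using part (a) for the events $\{U_l>\tau,\ g\notin S_l\}$ and part (b) for $S_l$. This gives
\[
\rho_l\bE\,{\textstyle\sum_l^*}\,1_{\{U_l>\tau\}}\leq C\tau^{1/8}+o(1).
\]
By the Cauchy--Schwarz inequality, Lemma \ref{number}, and Lemma \ref{transfer} with $s=16$,
\[
\rho_l\bE\,{\textstyle\sum_l^*}\,U_l^8\leq C\tau^8+C\tau^{1/16}+o(1).
\]
These constants do not depend on $\tau$, so the theorem follows from \eqref{DU}.
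\end{proof}

\section{Applications: the Poisson and lattice models}\label{s-appl}

In this section, we deduce Theorems \ref{main} and \ref{lattice}. Constants may now depend on $\mu$.

\subsection{Verification of the hypotheses}

In the coordinates $((u+v)/2,(u-v)/2)$, the original problem is the model $(1,2\mu,0,0)$. By \eqref{crude},
\begin{equation}\label{slow}
0\leq\chi(2w)-\chi(w)\leq C,\qquad\|M_w^w-\bE M_w^w\|_4\leq Cw.
\end{equation}
Also, $\chi(w)\to\infty$. Otherwise $M_n/n$ would have a finite limit, by Kingman's theorem. This is impossible by the Borel--Cantelli lemma, because $\int w^2\mu(dw)=\infty$.

An increasing sequence in $[0,jw]^2$ lies in an up-right path of fewer than $2j$ squares of side $w$. Applying \eqref{martin} to the absolute values of the centered passage times of these squares, we get
\begin{equation}\label{finite-size}
\chi(w)\leq2\,\bE M_w^w/w+C.
\end{equation}

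Now let $t=(u+v)/(2n)$ and $x=(u-v)/(2n\theta_n)$, and divide the weights by $\sigma_n$. Since $\sigma_n^2=2n^2\theta_n$, we obtain the model $(\theta_n,\nu_n,0,0)$, for which
\[
\nu_n((w,\infty))=\sigma_n^2\mu((\sigma_nw,\infty)),\qquad L^\infty(o,o')=\frac{M_n}{\sigma_n},\qquad\theta_n^2K(\rho)=\frac{\chi(\rho\sigma_n)}{\chi_n}.
\]
By \eqref{slow}, $\chi_n\leq C\log n$, and hence $\rho_*\sigma_n\to\infty$. Thus \eqref{tail} implies Hypotheses \ref{H1}.(i) and \ref{H2}. Since $1/\theta_n=o(\chi_n)$, \eqref{slow} also shows that, for every fixed $\Lambda$,
\begin{equation}\label{K-one}
\theta_n^2K(\rho)\to1\qquad\mbox{uniformly for }\rho\in[\rho_*,\Lambda].
\end{equation}
Hypothesis \ref{H1}.(ii) follows from \eqref{K-one}, superadditivity, and \eqref{finite-size} with $w=\rho_*\sigma_n\leq\rho_*n$. Both hypotheses remain true if the weights are divided by a further constant $\Lambda\geq1$, with $A$ depending on $\Lambda$.

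For large $w$, take $n=\lceil w\chi(w)\rceil$. Then $\chi_n\sim\chi(w)$ and $w/\sigma_n\asymp\theta_n$. Parts (b) and (c) of Theorem \ref{apriori} give $\chi(w)-\chi(2^{-m_0}w)\asymp\chi(w)^{-1/3}$. Hence $\chi(w)\asymp(\log w)^{3/4}$, which gives the orders of $\sigma_n$ and $\theta_n$. (Estimates of the mean of this kind are due to \cite{BSV1,BSV2}; we need this one only to identify the scales.)

\subsection{Convergence of the passage time}

We construct all these models from the LePage atoms \eqref{lepage}, giving to $(T_j,X_j)$ the weight
\[
W_j^{(n)}=\inf\{w\geq0:\ \nu_n((w,\infty))\leq W_j^{-2}\}.
\]
The atoms with positive weight have the required law. Moreover, $W_j^{(n)}\to W_j$ and $W_j^{(n)}\leq\sqrt A\,W_j$.

Let $G_{\e,n}$ be the value of $L^\infty(o,o')-K(\e)$ in the model $(\theta_n,\nu_n,\e,K(\e))$. It is the maximum of
\begin{equation}\label{functional}
\sum_iw_i-K(\e)\sum(\Delta t-g).
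\end{equation}
By \eqref{K-one}, the cost of a fixed chain tends to $\cE/2$, and for large $n$ the cost of every chain is at least $\cE/4$. As in the proof of Corollary \ref{tight}, the total weight is at most $Y''(1+\cE)^{2/3}$, with $Y''<\infty$ a.s.\ and not depending on $n$. So only finitely many chains ever have value at least $-1$, and on those the functional \eqref{functional} converges to the one in \eqref{def-G}. In particular, $G_\e$ is finite and $G_{\e,n}\to G_\e$ a.s.

Let $\eta>0$. By Corollary \ref{tight}, there is $\Lambda_0\geq1$, not depending on $\e$, such that for large $n$ the geodesics of $M_n/\sigma_n$ and $G_{\e,n}$ avoid the weights above $\Lambda_0$ with probability at least $1-\eta$. Write $\e=\Lambda2^{-J}$ with $\Lambda\in[\Lambda_0,2\Lambda_0)$. We divide the weights by $\Lambda$ and apply Theorem \ref{compare}. Since $\eta$ is arbitrary,
\[
\lim_{\e\to0}\limsup_{n\to\infty}\,\inf_{c\in\bR}\|M_n/\sigma_n-G_\e-c\|_{L^0}=0.
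\]
The quotient of $L^0$ by the closed subspace of constants is complete. In this quotient, $(G_\e)$ and $(M_n/\sigma_n)$ are therefore Cauchy and have the same limit. If $G$ represents the limit, then for suitable constants
\[
G_\e-b_\e\to G\quad\mbox{and}\quad(M_n-m_n)/\sigma_n\to G\quad\mbox{in probability}.
\]

The same truncation and Theorem \ref{apriori} show that $M_n/\sigma_n-K(1)$ is tight. So $m_n/\sigma_n-K(1)$ is bounded. Fix a large $u$. For large $n$, with probability at least $cu^{-3/2}$, there is an atom of weight above $4u$ with time in $[1/3,2/3]$ and $x^2\leq u/(6A)$. Passing through it gives a value of at least $K(1)+2u$ with conditional probability at least $1/2$, by \eqref{energy} and Theorem \ref{apriori}.(a). Hence $\bP(G\geq u)\geq c'u^{-3/2}$.

\subsection{Convergence of the geodesic}

As above, we divide the weights by a large $\Lambda$. Outside an event of small probability, $h^{(n)}$ is then the polygon of the geodesic of $L_0(o,o')$. We write $\theta=\theta_n$.

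{\em Step 1. The segments are short.} Let $\Omega_k$ be the event that $\cE_k\leq k^3$ and that all segments of $\cP_k$ have $g\leq2^{-k/16}$. We claim that $\bP(\Omega_k^c)\leq Ck^{-2}$.

Let $\delta=2^{-k/8}$, and consider a pair $(a,b)$ with $\delta^{1/2}\leq g\leq1$, in its frame. Except with probability $\exp(-c\delta^{-3/4})$, the middle third contains an atom with weight in $(\delta/2,\delta]$ and $x^2\leq\delta g/(24A)$. Passing through it reduces $K_k\sum g$ by at most $\delta/4$. The three errors $L_k-K_kg$ involved have $L^s$-norm at most $C_s\delta^2$. Thus
\[
\bP(L_0(a,b)=L_k(a,b))\leq C_s\delta^s\qquad\mbox{for every }s.
\]
Every segment of $\cP_k$ satisfies $L_0=L_k$. The claim follows from Proposition \ref{levels}.(a) and Mecke's formula, applied to the pairs of endpoints and atoms heavier than $\rho_k$ in $|x|\leq k^{3/2}$.

{\em Step 2. Tightness.} On $\Omega_k$, each segment of $\cP_k$ has duration at most $2^{-k/16}+\theta^2k^3$. On $\Omega_k\cap\Omega_{k+1}$, it follows that
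\[
\|h_{k+1}-h_k\|_\infty^2\leq(2^{-k/16}+\theta^2k^3)(k+1)^3.
\]
At any fixed time, the set $\{z:a\prec z\prec b\}$ has width at most $g(a,b)/\theta$. For $k^*=\lceil32\log_2(1/\theta)\rceil$, the geodesic is therefore within $\theta$ of $h_{k^*}$ on $\Omega_{k^*}$. Summing up to $k^*$, we see that the uniform distance from the geodesic to $h_k$ tends to $0$ in probability, as $n\to\infty$ and then $k\to\infty$. Since $\bE\cE_k\leq Ck$, the sequence $(h^{(n)})$ is tight in $C[0,1]$.

On $\Omega_k$, the geodesic visits an atom heavier than $\rho_k$. The distance from the set of such atoms to the axis $x=0$ is bounded below in probability. So every limit of $h^{(n)}$ is a.s.\ non-zero.

{\em Step 3. Stability.} Let $\mathcal H$ be the functional in \eqref{def-G}, restricted to the weights in $(\e,\Lambda]$. Fix $t\in(0,1)$, and let $\Phi(\lambda)=\max_\varphi\{\mathcal H(\varphi)+\lambda\varphi(t)\}$. Let $\varphi_0\in H_0^1$ be the tent function such that $\int\varphi_0'\varphi'=\lambda\varphi(t)$ for all $\varphi\in H_0^1$. We complete the square and use the invariance of the PRM under the shear by $\varphi_0$. This gives
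\[
\bE\Phi(\lambda)=\bE\Phi(0)+\lambda^2t(1-t)/2,
\]
where the expectations are finite by \eqref{Ny}. If $\varphi_1$ and $\varphi_2$ maximize $\mathcal H$ up to an error $\eta$, then
\[
\lambda(\varphi_1(t)-\varphi_2(t))\leq\Phi(\lambda)+\Phi(-\lambda)-2\Phi(0)+2\eta.
\]
Take $\lambda=\sqrt\eta$. The set of values at $t$ of these functions then has expected diameter at most $3\sqrt\eta$, uniformly in $\e$.

{\em Step 4. Conclusion.} Let $\e=\Lambda2^{-J}$, and let $l$ be given by Theorem \ref{compare}. Join the points of $\cP_l$ by geodesics of $L_l'$. By \eqref{sandwich}, the resulting chain $\pi$ is optimal for $L_0'(o,o')$ up to the error $\sum_{\cP_l}R_l-R_0(o,o')$, whose mean is at most $D_l$.

Let $Y_j$ be the variable $Y$ of \eqref{Ny} for $\delta=\rho_j$. The weight of $\pi$ is at most $C(1+\cE(\pi))^{1/3}\sum_{j\leq J}Y_j$. When the error is at most $1$, comparison with the empty chain gives $\cE(\pi)\leq C(\sum_{j\leq J}Y_j)^{3/2}$, which is of order $J^{3/2}$. Since $l\geq c_1J/8$, the bound on the durations in Step 2 shows that the polygon of $\pi$ is uniformly close to $h_l$, and hence to $h^{(n)}$. This holds with high probability when $J$, and then $n$, are large.

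By the convergence of \eqref{functional} and Step 3, the value of this polygon at $t$ is close in probability to that of a maximizer of $\mathcal H$. This maximizer depends neither on $n$ nor on $\mu$. So $h^{(n)}(t)$ is Cauchy in probability, with a limit which does not depend on $\mu$. By Step 2, $h^{(n)}$ converges in probability in $C[0,1]$. Theorem \ref{main} is proved. \qed

\subsection{The lattice model}

\begin{proof}[Proof of Theorem \ref{lattice}]
Fix a large $w_0$. Let $\mu$ be the measure on $(w_0,\infty)$ with $\mu((w,\infty))=-\log\bP(X\leq w)$, which satisfies \eqref{tail}. Identify the sites with the unit cells of $[0,n]^2$. We can couple the two models so that the weight of a site is the largest weight of an atom in its cell, and is at most $w_0$ if the cell is empty.

{\em Step 1. Comparison.} Among the atoms in the cells of a lattice path, call one {\em redundant} if it shares a row or a column with another one of at least the same weight. Let $D(w)$ be the maximum, over all paths, of the number of redundant atoms heavier than $w$.

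Suppose that $D(w)\geq6m$. Then some path contains $m$ disjoint pairs of atoms heavier than $w$, such that either each pair lies in a row, or each pair lies in a column. Listing them along the path, we get
\[
\bP(D(w)\geq6m)\leq2(Cw^{-2})^{2m}\binom{n+m}{m}\binom{n+2m}{2m}\leq\big(C'w^{-4}(1+n/m)^3\big)^m.
\]
Since $w_0$ is large, this gives $\bE D(w)\leq Cnw^{-4/3}$ for $w\geq w_0$. Integrating over $w$, the largest redundant weight of a path has mean at most $Cn$.

The other atoms of a path lie in distinct rows and columns, so they form an increasing sequence. Conversely, every increasing sequence lies in a lattice path. Thus every lattice geodesic contains an increasing sequence of weight at least $M_n-O_P(n)$. By Theorem \ref{apriori}.(a) and \eqref{slow}, this is at least $n\chi_n-O_P(n\log\chi_n)$.

{\em Step 2. The geodesics.} With probability tending to $1$, all weights in $[0,n]^2$ are at most $W=n\chi_n^{1/10}$. Consider the rectangles which have one corner at $(0,0)$ or $(n,n)$, and the opposite corner on a grid of mesh $n/\lceil\chi_n\rceil$. By \eqref{crude} and a union bound, with probability tending to $1$, each of them has passage time at most
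\[
\chi(W)\sqrt{\rm area}+n\chi_n^{1/5}.
\]
A path which visits a site at distance $d\geq n\chi_n^{-1/3}$ from the diagonal is covered by two such rectangles, the square roots of whose areas add up to at most $n+Cn/\chi_n-cd^2/n$. Since $\chi_n\leq\chi(W)\leq\chi_n+C\log\chi_n$, its increasing sequences have weight at most $n\chi_n-c'n\chi_n^{1/3}$. By Step 1, with probability tending to $1$, all geodesics stay within $n\chi_n^{-1/3}$ of the diagonal.

{\em Step 3. The passage time.} With probability tending to $1$, this strip has no weight above $W'=n\chi_n^{-1/8}$. The passage time then equals the one for the weights $X1_{\{X\leq W'\}}$. By the Efron--Stein inequality, the variance of the latter is at most the mean passage time for the weights $X^2 1_{\{X\leq W'\}}$. By \eqref{martin}, this is at most $CnW'=Cn^2\chi_n^{-1/8}$. The theorem follows, since $\chi_n\asymp(\log n)^{3/4}$.
\end{proof}

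\end{document}
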